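\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,a4}

\title[Weyl's law on almost every Liouville torus]{The optimal remainder estimate for Weyl's law on almost every Liouville torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Area}{\operatorname{Area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\Bi}{\operatorname{Bi}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\numberwithin{equation}{subsection}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}

\begin{document}

\begin{abstract}
We determine the order of growth of the remainder in Weyl's law on a typical Liouville torus. For almost every Liouville metric, in the sense of random Fourier coefficients, the remainder is $O(\lambda^{1/2+\epsilon})$ for all $\epsilon>0$ and is not $o(\lambda^{1/2})$. This is the conjectured exponent. The previous bound, due to H.~Lapointe, was $O(\lambda^{2/3})$ on a dense set of first category. We extend that bound to an open dense set, and show that its exponent is sharp on a residual subset of a nonempty open set. The proof combines separation of variables with a multilinear mean value estimate and the multiscale argument of J.~Bourgain and L.~Guth. It also gives Hardy's exponent in the lattice point problem for almost every smooth star-shaped planar domain.
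\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Liouville tori}
Let $\T=\R/\Z$, and let $\mathcal L$ be the open set of pairs $U=(U_1,U_2)\in C^\infty(\T)^2$ with $\min U_1>\max U_2$. Each such pair makes $T=\T^2$ into a Liouville torus, with metric
\[
ds^2=(U_1(q_1)-U_2(q_2))(dq_1^2+dq_2^2).
\]
We call $U$ a \emph{Morse pair} if all critical points of $U_1$ and $U_2$ are nondegenerate. We write $\Omega$ for the set of Morse pairs in which each function has only two critical points.

\begin{definition}
A random element of $C^\infty(\T)$ or $C^\infty(\T)^2$ is \emph{diffuse} if its real Fourier coefficients are independent and have absolutely continuous laws. A property holds for \emph{almost every} Liouville torus if, for every diffuse pair $U$, it holds almost surely on the event $U\in\mathcal L$.
\end{definition}

For instance, one may take any $U^0\in\mathcal L$ and $\tau>0$, and set
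\[
U_i(q)=U_i^0(q)+\tau\sum_{l\ge0}e^{-l}(\xi_{i,l}\cos2\pi lq+\xi'_{i,l}\sin2\pi lq),
\]
with $\xi_{i,l},\xi'_{i,l}$ independent and uniform in $[-1,1]$. A property of almost every Liouville torus is therefore prevalent in the sense of \cite{HSY}, and it holds for a dense set of analytic metrics.

\subsection{Weyl's law}
Let $\lambda_j$ be the eigenvalues of the Laplacian on $T$, repeated according to multiplicity, and put
\[
N(\lambda)=\#\{j:\sqrt{\lambda_j}\le\lambda\},\qquad R(\lambda)=N(\lambda)-\frac{\Area(T)}{4\pi}\lambda^2 .
\]
On any closed surface $R(\lambda)=O(\lambda)$ \cite{Ho}, and $R(\lambda)=o(\lambda)$ when the closed geodesics have measure zero \cite{DG}.

Estimating $R$ on the flat square torus is Gauss's circle problem, for which Hardy conjectured the bound $O(\lambda^{1/2+\epsilon})$. Sierpi\'nski's exponent $2/3$ has been lowered many times, notably to $131/208$ by Huxley \cite{Hu}, and most recently to $209/335\approx0.624$ by Cen, Gao, Zhang and Zhang \cite{CGZZ}. Colin de Verdi\`ere obtained the exponent $2/3$ on generic convex spheres of revolution \cite{CdV2}. Exponents slightly below $2/3$ are known for the disk and for annuli (see \cite{GJWY}).

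The spectrum of a Liouville torus was related to lattice points by Kosygin, Minasov and Sinai \cite{KMS}, and by Bleher, Kosygin and Sinai \cite{BKS}. They studied the almost periodic behaviour of $\lambda^{-1/2}R(\lambda)$ in the mean. Lapointe \cite{La} proved that $R(\lambda)=O(\lambda^{2/3})$ for the metrics in $\Omega$ which satisfy one curvature condition and three Diophantine conditions. These form a dense set of first category. To our knowledge this has remained the best pointwise bound.

The conjecture recorded in \cite[\S1.3]{La} is that $R(\lambda)=O(\lambda^{1/2+\epsilon})$ on every Liouville torus. Exceptions are to be expected: Popov \cite{Po} constructed special Liouville metrics for which the second term in Weyl's law can be computed, and showed that this term is unstable under deformations.

\subsection{Main results}
We prove that the conjecture is true almost everywhere.

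\begin{theorem}\label{thm1}
On almost every Liouville torus,
\[
R(\lambda)=O(\lambda^{1/2+\epsilon})\ \text{ for every }\epsilon>0,\qquad\text{and}\qquad R(\lambda)\ne o(\lambda^{1/2}).
\]
\end{theorem}

The next two theorems describe the situation from the point of view of Baire category. Weakly nondegenerate metrics are defined in section \ref{nondeg}. Within $\Omega$, they are those which satisfy the curvature condition of \cite{La}; no Diophantine condition is imposed.

\begin{theorem}\label{thm2}
The weakly nondegenerate metrics form an open dense subset of $\mathcal L$, and each of them satisfies $R(\lambda)=O(\lambda^{2/3})$.
\end{theorem}

\begin{theorem}\label{thm3}
There is a nonempty open set $\mathcal U\subset\Omega$ of weakly nondegenerate metrics such that, on a residual subset of $\mathcal U$, the bound $R(\lambda)=O(\lambda^\beta)$ fails for every $\beta<2/3$.
\end{theorem}

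Thus ``almost every'' in Theorem \ref{thm1} cannot be replaced by ``every'', or even by ``a residual set of''. In section \ref{domains} we prove the analogous upper bound for lattice points in planar domains.

\begin{remark}
Theorem \ref{thm1} does not identify any particular metric that satisfies the upper bound. It says nothing about flat tori or tori of revolution, and in particular it does not bear on the circle problem.
\end{remark}

The idea of the proof is as follows. The remainder is controlled by exponential sums along finitely many curves. On very short arcs, van der Corput's estimate already gives $\lambda^{1/2}$. A long arc can have a much larger sum only if, at some scale $\delta$, many separated subarcs have large sums simultaneously. This dichotomy is due to Bourgain and Guth \cite{BG}. For a random curve, about $\log\lambda/(2\log\delta^{-1})$ such subarcs behave as if they were independent, by a form of the classical diagonal count for Vinogradov's system. The resulting probability is just small enough to be summed over all scales, all positions and all $\lambda$. The use of mean values and the Borel--Cantelli lemma to get bounds which hold for almost all values of some parameters, uniformly in the others, is familiar from work on Weyl sums \cite{Wo,CS}.

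We write $e(x)=e^{2\pi ix}$ and $\psi(x)=x-\lfloor x\rfloor-\frac12$, and $\|x\|$ is the distance from $x$ to $\Z$. The notation $X\lesssim Y$ means $X=O(Y)$, and $X\asymp Y$ means $X\lesssim Y\lesssim X$. A dyadic number is a power of $2$. Throughout, $\lambda$ is large and $h=1/\lambda$.

\section{Eigenvalues of a Liouville torus}
In this section we reduce $R(\lambda)$ to lattice sums. For metrics in $\Omega$, a reduction of this kind appears in \cite{KMS,La}. We give a proof because we need arbitrary Morse pairs, and error terms which depend explicitly on the distance to a separatrix.

\subsection{Action integrals}
Given a bounded open interval $I$, we write $\sigma(c)=\dist(c,\partial I)$, and $\sigma(Y)=\inf_Y\sigma$ for $Y\subset I$.

\begin{definition}
A function $G\in C^\infty(I)$ with $G'>0$ is an \emph{action} if each endpoint of $I$ is of one of two types.
\begin{enumerate}
\item \emph{Regular}: $G$ is smooth up to the endpoint, and $G'>0$ there.
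\item \emph{Logarithmic}: $G'\asymp\log(1/\sigma)$ and $|G''|\asymp1/\sigma$ near the endpoint.
\end{enumerate}
\end{definition}

An action is bounded and satisfies
\begin{equation}\label{Gbounds}
1\lesssim G'\lesssim\log(2+1/\sigma),\qquad |G''|\lesssim1/\sigma .
\end{equation}
Moreover, $G'$ varies by a bounded factor on any interval $Y$ with $|Y|\le\sigma(Y)$.

Let $V$ be a Morse function on $\T$, and fix $c^*>\max V$. The \emph{gaps} of $V$ are the intervals between consecutive critical values, together with the \emph{top gap} $(\max V,c^*)$. For $c$ in a gap below $\max V$, the components of $\{V<c\}$ are called \emph{wells}. To each well we attach
\[
G(c)=\frac1\pi\int_{\text{well}}(c-V)^{1/2}dq,\qquad\theta=\tfrac12 .
\]
To the top gap we attach, with multiplicity two,
\[
G(c)=\frac1{2\pi}\int_0^1(c-V)^{1/2}dq,\qquad\theta=0 .
\]

\begin{lemma}\label{actions}
Each of these functions is an action on its gap.
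\end{lemma}

\begin{proof}
Let $c_0$ be an endpoint and $t=c-c_0$. We use a partition of unity in $q$ and the Morse lemma. The part of the integral away from the critical points of level $c_0$ is smooth up to $t=0$. If the well shrinks to a minimum, then
\[
G=t\int_{-1}^1\gamma(\sqrt t\,y)(1-y^2)^{1/2}dy
\]
with $\gamma$ smooth and $\gamma(0)>0$. The integral is even in $\sqrt t$, so the endpoint is regular.

In the other cases, any critical point of level $c_0$ approached by the domain of integration is a maximum. Each one contributes to $G'$ one or two integrals $\int_0^\infty\gamma(x)(t+x^2)_+^{-1/2}dx$, with $\gamma\in C_0^\infty$ and $\gamma(0)>0$. Such an integral is asymptotic to $\frac12\gamma(0)\log(1/|t|)$, and its derivative to $-\gamma(0)/(2t)$. For $t<0$ this is seen by substituting $y^2=t+x^2$. All these contributions have the same sign, so the endpoint is logarithmic if there is such a maximum, and regular otherwise.
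\end{proof}

\subsection{Nondegeneracy conditions}\label{nondeg}
A \emph{curve} is a triple $(I,G,F)$, where $G$ is an action on $I$, $F\in C^\infty(\bar I)$, and $F'\neq0$ at the logarithmic endpoints. We put
\[
f=F\circ G^{-1},\qquad W=F''G'-F'G'',
\]
so that $f'\circ G=F'/G'$ and $f''\circ G=W/G'^3$. An \emph{inflection} is a zero of $W$ in $I$ or at a regular endpoint, and its \emph{slope} is the value of $F'/G'$ there. The curve is \emph{nondegenerate} if all these zeros are simple. In that case they form a finite set $Z$, and
\begin{equation}\label{Wsize}
|W(c)|\asymp\frac{\dist(c,Z)}{\dist(c,\{\text{logarithmic endpoints}\})},
\end{equation}
where the distance to the empty set is taken to be $1$.

Let $U\in\mathcal L$ be a Morse pair, and fix $\max U_2<c_*<c^*<\min U_1$. Set
\[
F_1(c)=\frac1{2\pi}\int_0^1(U_1-c)^{1/2}dq,\qquad F_2(c)=\frac1{2\pi}\int_0^1(c-U_2)^{1/2}dq,
\]
for $c<\min U_1$ and $c>\max U_2$ respectively. The \emph{curves of the first kind} are the triples $(I,G,F_1)$, where $G$ runs over the actions of $U_2$. The \emph{curves of the second kind} are obtained in the same way from the pair $(-U_2,-U_1)$, with $-c_*$ in place of $c^*$. That pair defines the same metric with the coordinates exchanged. There are no inflections in the top gaps, since $F_1'<0<F_2'$ and $F_1'',F_2''<0$.

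\begin{definition}
A Morse pair is \emph{weakly nondegenerate} if neither $U_1$ nor $U_2$ has two critical points on the same level, and all its curves are nondegenerate.
\end{definition}

Now consider a family of curves $(I,G,F_a)$ in which $I$ and $G$ are fixed, and $F_a(c)$ is smooth on $\bar I\times\mathcal A$, with $\mathcal A$ open in a Euclidean space. The family is \emph{$d$-flexible} if the map $a\mapsto(\partial_c^jF_a(c))_{0\le j\le d}$ is a submersion for every $c\in\bar I$.

\begin{lemma}\label{sard}
In a $2$-flexible family, the following holds for almost every $a$. The curve is nondegenerate, no inflection is an endpoint, and the slope $\alpha$ of each inflection satisfies $\|n\alpha\|\gtrsim_\eta n^{-1-\eta}$ for all $n\ge1$ and $\eta>0$.
\end{lemma}

\begin{proof}
For fixed $c$, the map $a\mapsto(F_a'/G',W_a)$ is a submersion. This disposes of the regular endpoints. It also shows that $\mathcal Z=\{(c,a)\in I\times\mathcal A:W_a(c)=0\}$ is a manifold of dimension $\dim\mathcal A$ on which the slope is a submersion. Multiple zeros occur only at critical values of the projection $\mathcal Z\to\mathcal A$, and these form a null set by Sard's theorem. Almost every real number satisfies the Diophantine condition. So the points of $\mathcal Z$ where it fails form a null set, and so does their projection.
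\end{proof}

\begin{lemma}\label{flexible}
Given a Morse pair $U^0$ and $d\ge2$, there are a neighbourhood $\mathcal V=\mathcal V_1\times\mathcal V_2$ of $U^0$ and an integer $D$ with the following property. Take $U\in\mathcal V$, and let the Fourier coefficients of $U_1$ of order at most $D$ vary, subject to $U_1\in\mathcal V_1$. Then each curve of the first kind describes a $d$-flexible family. The same holds for $U_2$ and the curves of the second kind.
\end{lemma}

\begin{proof}
The derivative of $\partial_c^jF_1(c)$ along a variation $\varphi$ of $U_1$ is a nonzero multiple of $\int(U_1-c)^{-1/2-j}\varphi\,dq$. As $U_1$ is not constant, the functions $(U_1-c)^{-1/2-j}$, $0\le j\le d$, are linearly independent. So are their Fourier partial sums of order $D$, if $D$ is large. By compactness, one $D$ serves for all relevant $c$ and all $U_1$ near $U_1^0$.
\end{proof}

\subsection{Quantization rules}
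Let $V$ be a Morse function, and let $n(c)$ be the number of eigenvalues of $-h^2\partial_q^2+V$ on $\T$ which are at most $c$. For $\tau\in\R$ put
\[
\tilde n(c,\tau)=\begin{cases}2\lfloor\lambda G(c)+\tau\rfloor+1&\text{in the top gap},\\ \sum_{\text{wells}}\lfloor\lambda G(c)+\frac12+\tau\rfloor&\text{in the other gaps}.\end{cases}
\]

\begin{lemma}\label{BS}
There is a constant $C$ such that, if $h$ is small and $c$ lies in a gap with $\sigma=\sigma(c)\ge h^{1/2}$, then
\[
\tilde n(c,-Ch/\sigma)\le n(c)\le\tilde n(c,Ch/\sigma).
\]
\end{lemma}

\begin{proof}
Since $V$ is Morse, $|V'|$ is comparable to the distance to the nearest critical point, and $V(q)$ is within $O(V'(q)^2)$ of a critical value. Fix $\kappa>0$ with $\kappa\max|V''|\le\frac12$. To each turning point $q_0$, that is, each root of $V=c$, attach the length $\ell=\kappa|V'(q_0)|$. Then $\ell^2\gtrsim\sigma$, and $V'/V'(q_0)\in[\frac12,\frac32]$ on $[q_0-\ell,q_0+\ell]$.

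\emph{Away from the turning points.} Let $p=(c-V)^{1/2}$, and let $X$ be the set $\{V<c\}$ with the $\ell/2$-neighbourhoods of the turning points removed. On $X$ we have $p^2\ge\kappa V'^2/10$. Indeed, if this failed at $q$, then moving uphill we would reach a turning point within distance $\kappa|V'(q)|/5<\ell/2$. It follows that $\sigma+V'^2\lesssim p^2$ on $X$, and hence $\int_Xp^{-3}dq\lesssim1/\sigma$.

Let $u\ne0$ be a real solution of $h^2u''+(c-V)u=0$. With $y=\int p\,dq$ and $v=p^{1/2}u$, the equation becomes $v_{yy}+(\lambda^2-Q)v=0$, where
\[
Q=\tfrac12p''p^{-3}-\tfrac34p'^2p^{-4}=O(p^{-4})\quad\text{on }X.
\]
Write $v=r\sin\vartheta$ and $hv_y=r\cos\vartheta$. Then $\vartheta_y=\lambda-hQ\sin^2\vartheta$. Across any interval in $X$, the angle $\vartheta$ therefore increases by
\begin{equation}\label{prufer}
\lambda\int p\,dq+O(h/\sigma),
\end{equation}
and it crosses $\pi\Z$, upwards, exactly at the zeros of $u$.

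\emph{The top gap.} Here $X=\T$, and the lowest eigenvalue is less than $c$. For $j\ge1$, the $2j$-th and $(2j+1)$-th eigenfunctions have exactly $2j$ zeros per period \cite[Ch.~8]{CL}. Compare such an eigenfunction with the solution $u$ that vanishes at one of its zeros. By Sturm's theorem and \eqref{prufer}, the eigenvalue is at most $c$ if $j\le\lambda G-Ch/\sigma$, and exceeds $c$ if $j>\lambda G+Ch/\sigma$. This is the claim.

\emph{Near a turning point.} In the other gaps, cut $\T$ at a maximum point of $V$ in each component of $\{V>c\}$. By Dirichlet--Neumann bracketing, it is enough to treat one resulting interval $[q_-,q_+]$, with either boundary condition. This interval contains one well. Let $q_0$ be the left end of the well, and let $u$ satisfy the boundary condition at $q_-$. Since $V>c$ on $[q_-,q_0)$, we may assume that $u,u'>0$ on $(q_-,q_0]$.

Put $q=q_0+\ell t$ and $\hbar=h/\ell^2\lesssim h/\sigma$. On $[-1,1]$ the equation reads $\hbar^2u_{tt}+b(t)u=0$, where $b(0)=0$, $b'\asymp1$, and all derivatives of $b$ are uniformly bounded. We make Langer's substitution \cite[Ch.~11]{Ol}: define $\zeta(t)$ by $\zeta\zeta'^2=b$ and $\zeta(0)=0$. This function is uniformly smooth, with $\zeta'\asymp1$. As a function of $z=\hbar^{-2/3}\zeta$, the product $\Psi=\zeta'^{1/2}u$ satisfies
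\[
\Psi''+(z+O(\hbar^{4/3}))\Psi=0\quad\text{on }[z_-,z_+],\qquad\pm z_\pm\asymp\hbar^{-2/3},
\]
with $\Psi>0$ and $\Psi'\ge-\Psi$ at $z_-$.

By Sturm's theorem, the $j$-th zero of $\Psi$ lies between the $j$-th zeros of the solutions with the same Cauchy data of the two Airy equations in $z'=z\pm C\hbar^{4/3}$. Taking Wronskians at $z_-$, we see that these solutions are positive multiples of $\Ai(-z')+\beta\Bi(-z')$, with $\beta$ exponentially small in $1/\hbar$. Recall from \cite[Ch.~11]{Ol} that $\Ai(-z)=M\sin\Theta$ and $\Bi(-z)=M\cos\Theta$, where $M>0$, $\Theta$ increases from $\Theta(-\infty)=0$, and $\Theta=\frac23z^{3/2}+\frac\pi4+O(z^{-3/2})$ as $z\to+\infty$. Consequently $u$ has a zero $q$ with $t\in[\frac12,1]$, and if this is its $j$-th zero after $q_-$, then
\[
\lambda\int_{q_0}^qp=\tfrac23z^{3/2}=(j-\tfrac14)\pi+O(\hbar).
\]

\emph{Counting.} Normalize $\vartheta$ to equal $j\pi$ at this zero, and let $\hat q$ be a minimum point of $V$ in the well. By \eqref{prufer}, the value of $\vartheta$ at $\hat q$ is
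\[
\vartheta_-=\lambda\int_{q_0}^{\hat q}p+\frac\pi4+O(h/\sigma).
\]
Define $\vartheta_+$ symmetrically, starting from $q_+$. Since $p'(\hat q)=0$, these are ordinary Pr\"ufer angles, with $\tan\vartheta_\mp=\pm\lambda pu/u'$ for the respective solutions. By the oscillation theorem, the number of eigenvalues on $[q_-,q_+]$ which are at most $c$ is $\lfloor(\vartheta_-+\vartheta_+)/\pi\rfloor$. This equals $\lfloor\lambda G+\frac12+O(h/\sigma)\rfloor$.
\end{proof}

\subsection{Reduction to lattice sums}
Let $U\in\mathcal L$ be a Morse pair. Denote by $E_j$ the eigenvalues of $-h^2\partial_q^2+U_2$, and by $E_i'$ those of $h^2\partial_q^2+U_1$. Put
\[
n_1(c)=\#\{i:E_i'\ge c\},\qquad n_2(c)=\#\{j:E_j\le c\}.
\]
Fix a smooth nonincreasing function $\chi$, equal to $1$ for $c\le c_*$ and to $0$ for $c\ge c^*$, and set
\begin{align*}
\Sigma(\lambda)&=\sum_j\chi(E_j)\bigl(n_1(E_j)-2\lambda F_1(E_j)\bigr),\\
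\Sigma'(\lambda)&=\sum_i(1-\chi(E_i'))\bigl(n_2(E_i')-2\lambda F_2(E_i')\bigr).
\end{align*}
For a curve $(I,G,F)$ with a shift $\theta$, and for integers $k$ with $(k+\theta)/\lambda\in G(I)$, define
\[
c_k=c_k(\lambda)=G^{-1}\Bigl(\frac{k+\theta}\lambda\Bigr),\qquad\phi_\lambda(k)=\lambda F(c_k)=\lambda f\Bigl(\frac{k+\theta}\lambda\Bigr).
\]
We say that real numbers $z_k$ have \emph{tolerance} $\epsilon_k$ if
\[
\lfloor\phi_\lambda(k)-\epsilon_k\rfloor\le z_k\le\lfloor\phi_\lambda(k)+\epsilon_k\rfloor .
\]

\begin{prop}\label{reduction}
We have $R=\Sigma+\Sigma'+O(1)$. Moreover,
\[
\Sigma(\lambda)=2\sum_{(I,G,F_1)}\ \sum_{\sigma(c_k)\ge2\lambda^{-1/2}}\chi(c_k)\bigl(z_k-\phi_\lambda(k)+\tfrac12\bigr)+O(\lambda^{1/2}\log\lambda),
\]
where the outer sum runs over the curves of the first kind, with multiplicity, and the $z_k$ have tolerance $O(h/\sigma(c_k))$. The same holds for $\Sigma'$, with the curves of the second kind and the weight $1-\chi(-c)$.
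\end{prop}

\begin{proof}
By the min-max principle, $N(\lambda)$ is the number of nonpositive eigenvalues of $-h^2(\partial_{q_1}^2+\partial_{q_2}^2)-U_1+U_2$. Hence it is the number of pairs $(i,j)$ with $E_j\le E_i'$. Summing the identity $1=\chi(E_j)+1-\chi(E_i')+\int_{E_j}^{E_i'}\chi'$ over these pairs gives
\[
N=\sum_j\chi(E_j)n_1(E_j)+\sum_i(1-\chi(E_i'))n_2(E_i')+\int\chi'n_1n_2\,dc .
\]
The semiclassical functional calculus \cite[Ch.~8--9]{DS} gives, for $g\in C_0^\infty(\R)$,
\[
\sum_jg(E_j)=\frac1{2\pi h}\iint g(\xi^2+U_2(q))\,dq\,d\xi+O(h).
\]
There is no term of order $h^0$ because the subprincipal symbol vanishes. Taking $g=\chi F_1$, cut off below the spectrum, we find that the first sum is $\Sigma+\mathrm{const}\cdot\lambda^2+O(1)$. The second sum is treated in the same way.

By Lemma \ref{BS}, on $[c_*,c^*]$ the function $n_i-2\lambda F_i$ is bounded, and it equals $-2\psi(\lambda F_i)$ outside a set of measure $O(h)$. Its integral against a fixed smooth function is thus $O(h)$. Hence $\int\chi'n_1n_2=\mathrm{const}\cdot\lambda^2+O(1)$. Since $\Sigma$ and $\Sigma'$ are $O(\lambda)$, Weyl's law identifies the total coefficient of $\lambda^2$. This proves the first statement.

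In each gap of $U_2$, the function $\tilde n(c,0)$ jumps exactly at the points $c_k$, counted with multiplicity. As $G'\gtrsim1$, Lemma \ref{BS} gives $\tilde n(c-\tau,0)\le n_2(c)\le\tilde n(c+\tau,0)$ with $\tau=O(h^2/\sigma(c))$. Matching in increasing order, we can therefore assign distinct eigenvalues $E_j=c_k+O(h^2/\sigma(c_k))$ to the points with $\sigma(c_k)\ge2h^{1/2}$. The remaining eigenvalues below $c^*$ lie within $3h^{1/2}$ of the endpoints of the gaps. By Lemma \ref{BS} and \eqref{Gbounds} there are $O(\lambda^{1/2}\log\lambda)$ of them, and each contributes $O(1)$ to $\Sigma$.

For a matched eigenvalue put $z_k=(n_1(E_j)-1)/2$. Lemma \ref{BS}, applied to $-U_1$, shows that $z_k$ has the stated tolerance. Replacing $E_j$ by $c_k$ in $\chi$ and $F_1$ costs $\sum h/\sigma(c_k)=O(\log^2\lambda)$.
\end{proof}

\section{Proofs of the main results}
Section \ref{lattice} states the lattice point theorem behind both upper bounds, and proves its elementary part. The main estimate is in section \ref{meanvalue}, and it is applied in section \ref{scales}. The upper bounds for $R$ are deduced in section \ref{upper}. Section \ref{lower} completes the proof of Theorem \ref{thm1}, and section \ref{baire} proves Theorem \ref{thm3}.

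\subsection{Lattice points under a curve}\label{lattice}
Fix a curve $(I,G,F)$ and a shift $\theta$. Let
\[
\mathcal D(\lambda)=\sup\Bigl|\sum_{c_k\in Y}\bigl(z_k-\phi_\lambda(k)+\tfrac12\bigr)\Bigr|,
\]
where the supremum is over all intervals $Y\subset I$ with $\sigma(Y)\ge\lambda^{-1/2}$, and all $z_k$ of tolerance $\lambda^{-1/2}/\sigma(c_k)$.

\begin{theorem}\label{latticethm}
\begin{enumerate}
\item For a nondegenerate curve, $\mathcal D(\lambda)=O(\lambda^{2/3})$.
\item Let $0<\eta<1/10$ and $d\ge3/\eta$. In a $d$-flexible family, $\mathcal D(\lambda)=O(\lambda^{1/2+5\eta})$ for almost every $a$.
\end{enumerate}
\end{theorem}

We use three classical results. The first two \cite[Theorems 2.1, 2.2]{GK} concern a sum $\sum e(\phi(k))$ over an interval of length $X$.
\begin{itemize}
\item \emph{First derivative test.} If $\phi'$ is monotone and $\|\phi'\|\ge\kappa>0$, the sum is $O(1/\kappa)$.
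\item \emph{Second derivative test.} If $|\phi''|\asymp\mu\lesssim1$, the sum is $O(X\mu^{1/2}+\mu^{-1/2})$.
\end{itemize}
The third is Vaaler's theorem \cite{Va}. For each integer $H\ge1$, the function $\psi$ lies between two real trigonometric polynomials of degree at most $H$, whose constant terms are $O(1/H)$ and whose $n$-th coefficients are $O(1/|n|)$. After translating these by $\pm1/H$, we obtain real polynomials $T_H^\pm(x)=\sum_{|n|\le H}t_H^\pm(n)e(nx)$, with the same bounds, such that
\begin{equation}\label{vaaler}
T_H^-(x)\le z-x+\tfrac12\le T_H^+(x)\quad\text{if}\quad\lfloor x-1/H\rfloor\le z\le\lfloor x+1/H\rfloor .
\end{equation}
This applies to all the terms with $c_k\in Y$, provided $H\le\lambda^{1/2}\sigma(Y)$.

Suppose that $|Y|\le\sigma(Y)$, that $\sigma(Y)\ge\lambda^{-1/2}$, and that $|W|\asymp\rho$ on $Y$. Then $G'\asymp g$ on $Y$ for some $1\le g\lesssim\log\lambda$. The corresponding $k$ fill an interval of length $X$, and on this interval
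\begin{equation}\label{sizes}
X\asymp\lambda g|Y|,\qquad|\phi_\lambda''|\asymp\frac\rho{\lambda g^3}.
\end{equation}

For a nondegenerate curve, call $Y$ a \emph{Whitney interval} if $|Y|\le\dist(Y,Z\cup\partial I)$. We can partition $I\setminus Z$ into such intervals, with $O(1)$ of them at each dyadic distance from $Z\cup\partial I$. On each one, $\sigma$, $G'$ and $W$ vary by bounded factors.

\begin{proof}[Proof of Theorem \ref{latticethm}(1)]
The points within $\lambda^{-1/3}$ of an inflection or of a regular endpoint contribute $O(\lambda^{2/3})$ trivially. On a Whitney interval $Y$ in the rest of the range, let $\mu$ be the size of $|\phi_\lambda''|$. Apply \eqref{vaaler} with $H\asymp\min(\mu^{-1/3},\lambda^{1/2}\sigma(Y))$, followed by the second derivative test. The contribution of $Y$ is
\[
\lesssim X/H+X(H\mu)^{1/2}+\mu^{-1/2}\lesssim X\mu^{1/3}+\mu^{-1/2}+\lambda^{1/2}\log\lambda .
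\]
Let $s=\dist(Y,Z\cup\partial I)$. By \eqref{Wsize} and \eqref{sizes}, the first two terms are $O((\lambda s)^{2/3}+\lambda^{1/2})$ near a logarithmic endpoint. Elsewhere they are $O(\lambda^{2/3}s+(\lambda/s)^{1/2})$, with $s\ge\lambda^{-1/3}$. Summing over dyadic $s$ gives $O(\lambda^{2/3})$.
\end{proof}

That simple inflections do not spoil the exponent $2/3$ in lattice point problems goes back to \cite{CdV1}.

\subsection{A mean value estimate}\label{meanvalue}
Fix $\eta$ and $d$ as in Theorem \ref{latticethm}(2), an integer $A\ge(2/\eta)^{1/\eta}$, and constants $C_0,B\ge1$. In this section, implied constants may depend on these and on $G$.

An \emph{$A$-adic interval} is one of the form $[iA^{-l},(i+1)A^{-l})$. Its \emph{children} are the $A$ intervals of the next generation which it contains. For dyadic $K\ge1$ and weights $w_n=O(1/K)$, put
\[
S(Y)=S(Y;F,\lambda,w)=\sum_{K\le n<2K}w_n\sum_{c_k\in Y}e(n\lambda F(c_k)).
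\]
The points $c_k$ depend only on $G$, $\theta$ and $\lambda$. We consider an $A$-adic interval $J=[c_0,c_0+\delta)\subset I$ and a number $\rho$ such that
\begin{equation}\label{range}
\begin{gathered}
\lambda^{-1/4}\le\delta\le\lambda^{-\eta},\qquad\delta\le\sigma(J)\le K\delta^2,\qquad K\le\lambda^{1/2}|I|,\\
\delta/C_0\le\rho\le C_0/\delta,\qquad K\rho\delta\ge1 .
\end{gathered}
\end{equation}
Note that $K\delta\ge1$. Let $m$ be the least integer with $\lambda\delta^{2m-1}\le1$. Then $3\le m\le1/\eta$.

\begin{lemma}\label{square}
Assume \eqref{range}, and let $F$ be a smooth function with $\rho/4\le|W|\le4C_0\rho$ on $J$. Divide a child of $J$ into $K$ equal intervals $Y$. Then, for $K\le n<2K$,
\[
\sum_Y\Bigl|\sum_{c_k\in Y}e(n\lambda F(c_k))\Bigr|^2\lesssim\lambda\delta\log^3\lambda .
\]
\end{lemma}

\begin{proof}
By \eqref{sizes}, each inner sum has length $\asymp X=\lambda g\delta/K\gtrsim1$, and $|n\phi_\lambda''|\asymp\mu=K\rho/(\lambda g^3)$. The function $n\phi_\lambda'$ maps the $K$ ranges of summation to consecutive intervals of length $\asymp\nu=\mu X=\rho\delta/g^2\lesssim1$.

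Every inner sum is $O(X\mu^{1/2}+\mu^{-1/2})=O(\mu^{-1/2})$. If its image interval is at distance at least $j\nu$ from $\Z$, the sum is also $O(\min(X,1/(j\nu)))$. The intervals nearest to a given integer therefore contribute
\[
\lesssim\mu^{-1}+\sum_{j\ge1}\min\bigl(X,1/(j\nu)\bigr)^2\lesssim\mu^{-1}+X/\nu\lesssim\mu^{-1}.
\]
There are $O(K\nu+1)$ such integers. The total is $O(KX+\lambda g^3/(K\rho))$, and $1/(K\rho)\le\delta$.
\end{proof}

\begin{prop}\label{key}
Assume \eqref{range}, and let $J_1,\dots,J_m$ be pairwise nonadjacent children of $J$. Let $\mathcal R$ be the set of $b\in[-B,B]^{d+1}$ for which the polynomial $P_b(c)=\sum_{j=0}^db_j(c-c_0)^j$ satisfies $\rho/2\le|W|\le2C_0\rho$ on $J$. Then
\[
\int_{\mathcal R}\prod_{i=1}^m|S(J_i;P_b,\lambda,w)|^2\,db\lesssim\frac{\lambda^{m+3m\eta}}{\lambda K^2\delta}.
\]
\end{prop}

\begin{proof}
\emph{Localization.} Write $s=(c-c_0)/\delta$. For $u\in[-2,2]^{2m}$ put
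\[
Q_u(c)=\sum_{j=0}^{2m-1}u_j\,\delta^{\max(j,4)}s^j .
\]
By \eqref{Gbounds}, we have $Q_u''G'-Q_u'G''=O(\delta^2\log\lambda)=o(\rho)$ on $J$. So Lemma \ref{square} applies to $P_b+Q_u$ for every $b\in\mathcal R$.

Let $\omega\ge0$ be smooth, supported in $[-2,2]^{2m}$, and at least $1$ on $[-1,1]^{2m}$. It suffices to prove the stated bound, uniformly in $b\in\mathcal R$, for
\[
\mathcal I=\int\omega(u)\prod_{i=1}^m|S(J_i;P_b+Q_u,\lambda,w)|^2\,du .
\]
To see this, fix the $b_j$ with $j\ge2m$, and tile the space of the other coefficients by boxes with sides $\delta^{\max(4-j,0)}$. If a box contains a point $b\in\mathcal R$, the mean of the integrand over that box is $O(\mathcal I)$.

\emph{Orthogonality.} Divide each $J_i$ into $K$ equal intervals. A \emph{cell} $\tau$ is a choice, for each $i$, of an integer $n_i\in[K,2K)$ and one of these intervals $Y_i\subset J_i$. Then
\[
\prod_iS(J_i)=\sum_\tau S_\tau,\qquad S_\tau(u)=\prod_iw_{n_i}\sum_{c_k\in Y_i}e\bigl(n_i\lambda(P_b+Q_u)(c_k)\bigr).
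\]
By Lemma \ref{square}, on the support of $\omega$,
\begin{equation}\label{diagonal}
\sum_\tau|S_\tau|^2\lesssim(K^{-1}\lambda\delta\log^3\lambda)^m .
\end{equation}
Introduce
\[
\Phi_j(x,s)=\sum_{i=1}^mx_is_i^j,\qquad y_j=\frac1{\lambda\delta^{\max(j,4)}}\qquad(0\le j<2m).
\]
Each term in the expansion of $S_\tau$ is a constant times $e(\xi\cdot u)$, where $\xi_j=K\Phi_j(x,s)/y_j$, $x_i=n_i/K$, and $s_i$ lies in the rescaled interval $Y_i$. Say that two cells \emph{interact} if they contain frequencies with $\max_j|\xi_j-\xi_j'|\le\lambda^\eta$. Since $\hat\omega$ decays rapidly, all the pairs which do not interact contribute $O(1)$ to $\mathcal I$. If each cell interacts with at most $\mathcal N$ cells, it follows that
\begin{equation}\label{schur}
\mathcal I\le\mathcal N\int\omega\sum_\tau|S_\tau|^2\,du+O(1).
\end{equation}

\emph{Counting interactions.} Consider $\Phi=(\Phi_j)$ on the compact box where $x\in[1,2]^m$ and each $s_i$ lies in the closure of the rescaled $J_i$. These closures are disjoint. The map $\Phi$ is injective, because a signed measure with at most $2m$ atoms which annihilates all polynomials of degree less than $2m$ is zero. Its differential is injective by Hermite interpolation at $s_1,\dots,s_m$. Hence $\Phi$ is bi-Lipschitz. The constants are uniform, since only finitely many boxes occur.

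Represent each cell by the point $(x,s)$ given by the $n_i$ and the left endpoints of the $Y_i$. The images of these points under $\Phi$ lie in a bounded set, and their mutual distances are $\gtrsim1/K$. If two cells interact, the $j$-th coordinates of their images differ by $O((1+\lambda^\eta y_j)/K)$. Comparing volumes, we get
\[
\mathcal N\lesssim\prod_{j=0}^{2m-1}\min(K,1+\lambda^\eta y_j).
\]
Put $y=y_{2m-1}=1/(\lambda\delta^{2m-1})\ge1$. Since $m\ge3$, we have $y_{2m-2}=\delta y$. For $j\le2m-3$ we have $y_j\le1$, by the minimality of $m$ and because $\lambda\delta^4\ge1$. Thus
\[
\mathcal N\lesssim\lambda^{2m\eta}\min(K,y)\max(1,\delta y)\le\lambda^{2m\eta}K\delta y,
\]
where the last step uses $K\delta\ge1$ in the case $\delta y\le1$. Together with \eqref{diagonal} and \eqref{schur}, this gives
\[
\mathcal I\lesssim\lambda^{3m\eta}\,\frac{K\delta}{\lambda\delta^{2m-1}}\Bigl(\frac{\lambda\delta}K\Bigr)^m+1=\frac{\lambda^{m+3m\eta}}{\lambda K^2\delta}\,(K\delta)^{3-m}+1 .
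\]
As $m\ge3$ and $K\delta\ge1$, the proposition follows.
\end{proof}

\subsection{From short arcs to long arcs}\label{scales}
We now prove Theorem \ref{latticethm}(2). Let $\mathcal W(\lambda,K)$ be the set of the $O(\log^2\lambda)$ weight sequences
\[
w_n=t_H^\pm(n)\,(n/2K)^r,\qquad H\le\lambda\text{ dyadic},\quad0\le r\le\log\lambda .
\]

\begin{lemma}\label{few}
For almost every $a$ and every integer $C_0\ge1$, the following holds when $\lambda$ is large enough. Suppose that $K$ and $\rho$ are dyadic, $\lambda\in K^{-1}\Z$, $w\in\mathcal W(\lambda,K)$, that $J$ satisfies \eqref{range}, and that $\rho\le|W_a|\le C_0\rho$ on $J$. Then at most $2/\eta$ children $J'$ of $J$ have $|S(J';F_a,\lambda,w)|>\lambda^{1/2+2\eta}$.
\end{lemma}

\begin{proof}
We may fix $C_0$ and restrict $a$ to a compact set $\mathcal A_0$. First fix $K,\rho,\lambda,w$ and $J$. If the conclusion fails, then $m$ pairwise nonadjacent children have large sums. There are $O(1)$ ways to choose them.

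Let $P_{b(a)}$ be the Taylor polynomial of $F_a$ of degree $d$ at $c_0$. Replacing $F_a$ by $P_{b(a)}$ changes each sum by $O(K\lambda^2\delta^{d+1})=O(1)$, and changes $W$ by $O(\delta^{d-1}\log\lambda)=o(\rho)$. So $b(a)\in\mathcal R$ for a suitable $B$. By flexibility and the compactness of $\mathcal A_0\times\bar I$, the image of Lebesgue measure on $\mathcal A_0$ under $a\mapsto b(a)$ has a density bounded uniformly in $c_0$. Proposition \ref{key} and Chebyshev's inequality now show that the bad values of $a$ have measure
\[
\lesssim\lambda^{-m-4m\eta}\,\frac{\lambda^{m+3m\eta}}{\lambda K^2\delta}\le\frac{\lambda^{-3\eta}}{\lambda K^2\delta}.
\]

For given $K$ and $\delta$, there are $O(K\Lambda)$ values of $\lambda$ in $[\Lambda,2\Lambda]\cap K^{-1}\Z$. There are $O(K\delta)$ intervals $J$ of length $\delta$ with $\sigma(J)\le K\delta^2$. The number of choices of $K,\delta,\rho,w$ is $O(\log^5\Lambda)$. The total measure is therefore $O(\Lambda^{-3\eta}\log^5\Lambda)$. This is summable over dyadic $\Lambda$, and the Borel--Cantelli lemma applies.
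\end{proof}

From now on we fix $a$ satisfying the conclusions of Lemmas \ref{sard} and \ref{few}. Implied constants may depend on $a$.

\begin{lemma}\label{net}
Let $K$ be dyadic, $\lambda\in K^{-1}\Z$ and $w\in\mathcal W(\lambda,K)$. For every interval $Y$ with $K\le\lambda^{1/2}\sigma(Y)$,
\[
|S(Y)|\lesssim\lambda^{1/2+4\eta}\log\lambda .
\]
\end{lemma}

\begin{proof}
Consider first the points within $\lambda^{-\eta}/K$ of an inflection of slope $\alpha$. There $n\phi_\lambda'=n\alpha+O(\lambda^{-2\eta}/K)$, while $\|n\alpha\|\gtrsim\lambda^{-\eta}/K$. By the first derivative test on each side of the inflection, these points contribute $O(K\lambda^\eta)=O(\lambda^{1/2+\eta})$.

The rest of $Y$ is a union of $O(\log\lambda)$ Whitney intervals $Y'$. By \eqref{Wsize} there is an integer $C_0$, depending only on the curve, such that each $Y'$ has a dyadic $\rho$ with
\[
\rho\le|W|\le C_0\rho\ \text{ and }\ |Y'|/C_0\le\rho\le C_0/\sigma\ \text{ on }Y',\qquad K\rho\gtrsim\lambda^{-\eta}.
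\]
Apart from two end pieces of length at most $1/\lambda$, each $Y'$ is a union of $O(\lambda^\eta)$ $A$-adic intervals $J$ of length $\delta\le\lambda^{-\eta}$. It is enough to show that $|S(J)|\lesssim\lambda^{1/2+3\eta}$ for each of them.

Call $J$ \emph{short} if $K\rho\delta^2\le C_0$. In that case the second derivative test and \eqref{sizes} give
\[
|S(J)|\lesssim\lambda^{1/2}\bigl(\delta(K\rho)^{1/2}+g^{3/2}(K\rho)^{-1/2}\bigr)\lesssim\lambda^{1/2+\eta}.
\]
If $J$ is not short, then $K\rho\delta\ge1$ and $\sigma(J)\le C_0/\rho<K\delta^2$. Since $K\le\lambda^{1/2}\sigma(J)$, this forces $\delta>\lambda^{-1/4}$. Thus \eqref{range} holds, and Lemma \ref{few} gives
\[
|S(J)|\le A\lambda^{1/2+2\eta}+\frac2\eta\max_{J'}|S(J')|,
\]
where the maximum is over the children of $J$. We iterate this inequality. A short interval is reached after at most $\log\lambda/\log A$ steps, and $(2/\eta)^{\log\lambda/\log A}\le\lambda^\eta$ by the choice of $A$. Hence $|S(J)|\lesssim\lambda^{1/2+3\eta}$.
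\end{proof}

\begin{proof}[Proof of Theorem \ref{latticethm}(2)]
We first remove the restriction $\lambda\in K^{-1}\Z$. Let $w_n=t_H^\pm(n)$, where $K\le H\le\lambda^{1/2}\sigma(Y)$ are dyadic. Choose $\lambda_0\in K^{-1}\Z$ with $0\le\lambda_0-\lambda\le1/K$. Up to $O(1)$ terms, we may restrict the sum to the $k$ for which both $c_k(\lambda)$ and $c_k(\lambda_0)$ lie in $Y$. We have
\begin{equation}\label{ftilde}
\partial_\lambda\phi_\lambda(k)=\tilde f\Bigl(\frac{k+\theta}\lambda\Bigr),\qquad\tilde f(t)=f(t)-tf'(t).
\end{equation}
The function $\tilde f$ is bounded and piecewise monotone, since $\tilde f'=-tf''$. So $\Delta(k)=\phi_\lambda(k)-\phi_{\lambda_0}(k)$ has supremum and total variation $O(1/K)$. Expand
\[
e(n\Delta(k))=\sum_{r\ge0}\frac{(2\pi i)^r}{r!}\,(n/2K)^r\,(2K\Delta(k))^r .
\]
The last factor has supremum and total variation at most $C^r$, for a constant $C$. The terms with $r>\log\lambda_0$ contribute $O(1)$ trivially. For the others we use partial summation in $k$ and Lemma \ref{net} at $\lambda_0$. This yields $|S(Y;F_a,\lambda,w)|\lesssim\lambda^{1/2+4\eta}\log\lambda$.

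Now split the interval in the definition of $\mathcal D(\lambda)$ into $O(\log\lambda)$ intervals $Y$ with $|Y|\le\sigma(Y)$. On each of them apply \eqref{vaaler}, with $H$ the largest dyadic number not exceeding $\lambda^{1/2}\sigma(Y)$. The constant term contributes $O(\lambda^{1/2}\log\lambda)$. The other terms form $O(\log\lambda)$ sums $S(Y)$ and their conjugates. Hence $\mathcal D(\lambda)\lesssim\lambda^{1/2+4\eta}\log^3\lambda$.
\end{proof}

\subsection{Bound on the remainder term}\label{upper}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm1}]
A diffuse pair is almost surely a Morse pair, by Sard's theorem applied to the Fourier coefficients of order one. Fix $\eta$ and $d\ge3/\eta$. Countably many of the neighbourhoods $\mathcal V$ of Lemma \ref{flexible} cover the Morse pairs, so we may work in one of them, with a fixed $\chi$.

Condition on $U_2$ and on the Fourier coefficients of $U_1$ of order greater than $D$. The remaining coefficients have an absolutely continuous law, and they parametrize a $d$-flexible family for each of the finitely many curves of the first kind. By Theorem \ref{latticethm}(2), Proposition \ref{reduction} and partial summation, $\Sigma(\lambda)=O(\lambda^{1/2+5\eta})$ for almost all values of these coefficients.

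Restricted to rational $\lambda$, this bound is a Borel condition on $U$. By Fubini's theorem it holds almost surely on $\mathcal V$. The same is true of $\Sigma'$, by symmetry. Thus $R(\lambda)=O(\lambda^{1/2+5\eta})$ for rational $\lambda$, and then for all $\lambda$ by right continuity. Finally, let $\eta\to0$ along a sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The bound follows from Proposition \ref{reduction}, Theorem \ref{latticethm}(1) and partial summation.

Morse pairs with distinct critical values form an open dense set. On this set the gaps and wells deform continuously, and the computation in Lemma \ref{actions} is locally uniform in $U$. So $W$ stays away from zero in uniform neighbourhoods of the logarithmic endpoints, while elsewhere $W$ and $W'$ depend continuously on $U$. Nondegeneracy of the curves of either kind is therefore an open condition. It is dense by Lemmas \ref{sard} and \ref{flexible}.
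\end{proof}

\subsection{Optimality of the exponent}\label{lower}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm1}]
Let $U$ be a Morse pair. Along a unit speed geodesic, $p_1^2=U_1-c$ and $p_2^2=c-U_2$ for some constant $c$. After a change of time, the two motions $\dot q_i=p_i$ decouple. A closed geodesic has length $\oint p_1dq_1+p_2dq_2$.

On $(\max U_2,\min U_1)$ the functions $F_1,F_2$ are strictly concave. Also $F_2'\to+\infty$ at the left end and $F_1'\to-\infty$ at the right end. The closed geodesics in this range wind $n\ge1$ and $l\ge1$ times in the two directions. They occur where $nF_1'+lF_2'=0$, so their length is $2\pi\max(nF_1+lF_2)$. The least such length is $L=2\pi(F_1+F_2)(\hat c)$, where $\hat c$ maximizes $F_1+F_2$. It is attained on the four invariant tori
\begin{equation}\label{tori}
p_1=\pm(U_1-\hat c)^{1/2},\qquad p_2=\pm(\hat c-U_2)^{1/2}.
\end{equation}

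We claim that almost surely no other closed geodesic has length $L$. By symmetry, consider those with $c\le\max U_2$; the existence of one of length $L$ is a closed condition on the Morse pair. Condition on $U_2$. Such a geodesic has length $2\pi(nF_1(c)+\Gamma(c))$ with $n\ge1$, and there are two cases.
\begin{itemize}
\item The number $c$ lies in a gap, $\Gamma$ is an integer multiple of the action of a well, and $c$ is a critical point of $nF_1+\Gamma$.
\item The number $c$ is a critical value of $U_2$, and $\Gamma(c)$ is one of countably many constants determined by $U_2$.
\end{itemize}
Locally in $U$, only boundedly many $n$ can give the length $L$. The derivative of $nF_1(c)+\Gamma(c)-L/2\pi$ along a variation $\varphi$ of $U_1$ is
\[
\frac1{4\pi}\int\bigl(n(U_1-c)^{-1/2}-(U_1-\hat c)^{-1/2}\bigr)\varphi\,dq .
\]
The bracket is not identically zero, since $c\ne\hat c$ and $U_1$ is not constant. As in Lemma \ref{flexible}, it follows that $nF_1+\Gamma-L/2\pi$ has nonzero gradient with respect to finitely many Fourier coefficients of $U_1$. This excludes the second case for almost all values of these coefficients. By Sard's theorem, for almost all values $0$ is also a regular value of $c\mapsto nF_1+\Gamma-L/2\pi$, which excludes the first case. The claim follows by Fubini's theorem.

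The tori \eqref{tori} form a clean fixed point set of dimension $2$ in the unit cosphere bundle, because $F_1''+F_2''\ne0$. They are graphs of closed one-forms of unit norm. Hence their geodesics minimize length in their homotopy classes, and all have Morse index zero.

In the trace formula of Duistermaat and Guillemin \cite[Theorem 4.5]{DG}, each clean component of dimension $2$ contributes a nonzero term of order $\lambda^{1/2}$, whose phase is determined by the length and the Morse index. So the four contributions add. For a Schwartz function $g$, with $\hat g$ supported close to $L$ and $\hat g(L)\ne0$, we obtain
\[
\Bigl|\sum_jg(\lambda-\sqrt{\lambda_j})\Bigr|\asymp\lambda^{1/2}.
\]
All moments of $g$ vanish, so this sum equals $\int_0^\infty g'(\lambda-\mu)R(\mu)\,d\mu+O(1)$. Therefore $R(\lambda)\ne o(\lambda^{1/2})$.
\end{proof}

\subsection{The exceptional metrics}\label{baire}

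\begin{lemma}\label{rational}
Suppose that a weakly nondegenerate metric has exactly one inflection with rational slope, and that this inflection is not an endpoint. Then $R(\lambda)\ne o(\lambda^{2/3})$.
\end{lemma}

\begin{proof}
Let the inflection be at $t=t_0$ on the graph of $f$, and let $n_*$ be the denominator of its slope $\alpha$. With $\tilde f$ as in \eqref{ftilde}, put $L=n_*\tilde f(t_0)$ and
\[
\mathcal M=\frac1\Lambda\int_\Lambda^{2\Lambda}R(\lambda)e(-L\lambda)\,d\lambda .
\]
We show that $|\mathcal M|\asymp\Lambda^{2/3}$. Insert Proposition \ref{reduction}, and discard the terms with $\sigma(c_k)<\Lambda^{-2/5}$, which contribute $O(\Lambda^{3/5}\log\Lambda)$. The remaining terms have tolerance $O(\Lambda^{-3/5})$.

On every curve of the metric we have $t>0$, $f>0$ and $f'<0$, so $\partial_\lambda\phi_\lambda(k)=\tilde f\asymp1$. Replacing $z_k$ by $\lfloor\phi_\lambda(k)\rfloor$ therefore changes $\mathcal M$ by $O(\Lambda^{2/5})$. Now use the boundedly convergent series $-\psi(x)=\sum_{n\ne0}e(nx)/(2\pi in)$.

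If $|n|$ exceeds a large constant $n_0\ge n_*$, the phase $n\phi_\lambda(k)-L\lambda$ has a piecewise monotone $\lambda$-derivative of size $\asymp|n|$. The integral in $\lambda$ is then $O(1/|n|)$ for each $k$. So these $n$ contribute $O(1)$ to $\mathcal M$.

For $|n|\le n_0$ we sum over $k$ first. Outside small fixed neighbourhoods of the inflections, the second derivative test on Whitney intervals gives $O(\lambda^{1/2}\log^3\lambda)$. Near an inflection whose slope is not in $n^{-1}\Z$, the first derivative test gives $O(1)$. There remain the integers $n=jn_*$, $j\ne0$, near $t_0$. With a smooth cutoff $v$ equal to $1$ near $t_0$, Poisson summation turns the sum into
\[
e(n\alpha\theta)\,\lambda\int v(t)\,e\bigl(\lambda n(f(t)-\alpha t)\bigr)dt+O(1)=\gamma_j\lambda^{2/3}e(jL\lambda)+O(\lambda^{1/3}).
\]
Here $\gamma_j\ne0$, because $f''(t_0)=0\ne f'''(t_0)$. Only the term $j=1$ survives the averaging in $\lambda$.
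\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $\mathcal U$ be the open set of weakly nondegenerate pairs in $\Omega$ for which $W$ changes sign on the curve attached to the well of $U_2$. To see that it is nonempty, take $U_2=\min U_2+q^2$ near its minimum. Then $G$ is linear near $\min U_2$, so $W=F_1''G'<0$ there. On the other hand, $W\to+\infty$ as $c$ increases to $\max U_2$. This sign change persists for nearby weakly nondegenerate pairs.

We claim that the metrics of Lemma \ref{rational} are dense in $\mathcal U$. By Lemmas \ref{sard} and \ref{flexible}, we may start from a pair with no inflection at an endpoint. The number of inflections is then locally constant. Let $\tilde c_1,\dots,\tilde c_r$ be the inflections on the curves of the first kind, with slopes $\alpha_1,\dots,\alpha_r$.

Since $(F_1'/G')'$ vanishes at $\tilde c_i$, the derivative of $\alpha_i$ along a variation $\varphi$ of $U_1$ is a nonzero multiple of $\int(U_1-\tilde c_i)^{-3/2}\varphi\,dq$. These functionals are linearly independent. So a small change of $U_1$ makes $\alpha_1$ rational and the other $\alpha_i$ irrational. Next add to $U_2$ a small multiple of a nonnegative bump function supported where $U_2>\max\tilde c_i$. This does not change the $\alpha_i$, and it moves every slope on the curves of the second kind with nonzero speed. We can therefore make all of those irrational, which proves the claim.

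The eigenvalues and the area depend continuously on the metric. So for each $\beta<2/3$ and $C>0$, the set
\[
\{U\in\mathcal U:|R(\lambda)|\le C\lambda^\beta\text{ for all }\lambda\ge1\}
\]
is closed in $\mathcal U$. By the claim and Lemma \ref{rational}, it has empty interior. Taking the union over rational $\beta$ and $C$ completes the proof.
\end{proof}

\section{Planar domains}\label{domains}

\subsection{Statement of the result}
For a positive function $r\in C^\infty(\T)$, let $\mathcal B$ be the closed star-shaped domain whose boundary lies at distance $r(\omega)$ from the origin in the direction of angle $2\pi\omega$. For smooth convex domains of positive curvature, Huxley \cite{Hu} proved that the lattice point discrepancy of $\lambda\mathcal B$ is $O(\lambda^{131/208+\epsilon})$. For almost every rotation of a convex domain of finite type, Guo \cite{Gu} obtained an exponent slightly below $2/3$. The survey \cite{Sc} describes other results on randomized versions of the problem. If the shape of the domain is randomized, the conjectured exponent is attained.

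\begin{theorem}\label{thm4}
Let $r$ be diffuse. Almost surely on the event $\min r>0$,
\[
\#(\Z^2\cap\lambda\mathcal B)=\Area(\mathcal B)\lambda^2+O(\lambda^{1/2+\epsilon})\quad\text{for every }\epsilon>0 .
\]
\end{theorem}

\subsection{Proof of Theorem \ref{thm4}}
We work in a small neighbourhood of a given function $r^0$. Choose a smooth partition of unity in the plane, valid throughout this neighbourhood, each of whose members $v$ is of one of two types. Either its support misses $\partial\mathcal B$, or it lies in an open rectangle in which, after a symmetry of $\Z^2$, the domain is given by $y\le F(x)$ for $x\in I$.

The Euler--Maclaurin formula in $y$, followed by Poisson summation in $x$, gives
\[
\sum_{(k,l)\in\lambda\mathcal B}v\Bigl(\frac k\lambda,\frac l\lambda\Bigr)=\lambda^2\iint_{\mathcal B}v-\sum_kv\Bigl(\frac k\lambda,F\Bigl(\frac k\lambda\Bigr)\Bigr)\psi\Bigl(\lambda F\Bigl(\frac k\lambda\Bigr)\Bigr)+O(1),
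\]
where the last sum is absent for $v$ of the first type. By partial summation, that sum is $O(\mathcal D(\lambda))$ for the curve with $G(c)=c$ and $\theta=0$.

To first order, a variation $\varphi$ of $r$ changes $F(x)$ by $\varphi(\omega(x))$ times a nonvanishing smooth function. Here $\omega(x)$ is the angular coordinate of $(x,F(x))$, and $\omega'(x)\ne0$. Trigonometric polynomials of degree at most $d$ realize all $d$-jets at any point. So the Fourier coefficients of $r$ of order at most $d$ parametrize a $d$-flexible family. We conclude by Theorem \ref{latticethm}(2) and Fubini's theorem, as in section \ref{upper}. \qed

\end{document}
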